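\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Smooth elliptic systems with nonsingular characteristics]
{The Poincar\'e lemma and the Cartan--K\"ahler theorem for smooth elliptic
systems with nonsingular characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
In this note we prove two local existence theorems for formally integrable
elliptic systems with $C^\infty$ coefficients whose complex characteristic
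scheme is nonsingular. The first (Theorem \ref{thm:spencer}) says that the
Spencer sequence of such a linear system is exact. This establishes the
conjecture of D.~C.~Spencer (see Conjecture \ref{conj:sp}) for these systems,
and also for a class of systems with double characteristics. The second
(Theorem \ref{thm:CK}) concerns nonlinear systems and says that every finite jet
of a formal solution is the jet of a smooth solution. Thus the existence
assertion of the Cartan--K\"ahler theorem holds for them without analyticity.
We do not settle Spencer's conjecture for arbitrary characteristic schemes.

The conjecture is known for analytic coefficients (see \cite{Sp}), for constant
coefficients (Ehrenpreis and Malgrange, see \cite{H2}), and for symbols which
satisfy the metric condition called the $\delta$-estimate (\cite{Sw},
\cite{Mac}). The work closest to ours is that of V.~Guillemin and S.~Sternberg
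\cite{GS} and of M.~Kuranishi \cite{K} on subelliptic estimates for complexes
and boundary problems with simple characteristics. The reduction to a Koszul
complex with a positive Levi form belongs to that circle of ideas and, in the
analytic category, to \cite{SKK}. For nonlinear systems, a smooth
Cartan--K\"ahler theorem was proved by D.~Yang \cite{Y} in the hyperbolic case.
We know of no earlier proof of either of our theorems in the generality stated.

Both theorems follow from one weighted estimate on a ball. It is uniform in the
coefficients, and it requires only the principal symbols, not the operators, to
form a complex. We can therefore apply it to the diagonal blocks of a complex
with double characteristics, and to the linearization of a nonlinear system at
an approximate solution. The estimate is in turn reduced to a semiclassical
one, in which the role of the Planck constant is played by the square of the
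distance to the boundary.

Several standard ideas enter the argument. The passage from weighted estimates
to existence follows \cite{H1} and \cite{AV}. The treatment of double
characteristics is modelled on Calder\'on's uniqueness theorem (\cite{H3},
Section 28.1). The iteration on shrinking balls follows S.~Webster's proof of
the Newlander--Nirenberg theorem \cite{W}, and the use of sequences which are
nearly complexes in such an iteration goes back to R.~Hamilton \cite{Ha}.

The paper is arranged as follows.

In Section \ref{section:formal} we recall the formal theory needed to state
Conjecture \ref{conj:sp}.

Section \ref{section:symbols} describes the class of symbols with which we work
and their normal form.

In Section \ref{section:linear} we state the estimate (Theorem \ref{thm:main})
and deduce the results on linear systems. Section \ref{section:CK} applies it to
nonlinear systems.

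Section \ref{section:semi} contains the semiclassical estimate (Theorem
\ref{thm:semi}). In Section \ref{section:boundary} we show that it implies
Theorem \ref{thm:main}.

\section{The formal theory of overdetermined systems}\label{section:formal}
The facts quoted in this section may be found in \cite{G1}, \cite{G2},
\cite{Sp} and in Chapters IX and X of \cite{BCG}.

\subsection{Review of formal integrability}
Let $X$ be a $C^\infty$ manifold of dimension $n$ with cotangent bundle $T^*$.
An equation of order $k$ is a fibered submanifold $R_k$ of the bundle of
$k$-jets of sections of a fibered manifold over $X$, whose vertical tangent
bundle we denote by $E$. Let $R_l$, $l\geq k$, be the prolongations of $R_k$, and
let $g_l\subset S^lT^*\otimes E$ be their symbols, which are families of vector
spaces over $R_k$. The equation is {\em formally integrable} if, for all
$l\geq k$, $g_{l+1}$ is a vector bundle and $R_{l+1}\to R_l$ is onto. In this case
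$R_{l+1}\to R_l$ is an affine bundle modelled on $g_{l+1}$.

A {\em linear} equation is a vector subbundle of the jet bundle of a vector
bundle $E$. Linear equations are taken over $\bbC$, nonlinear ones over $\bbR$.

At a point of $R_k$ the principal symbol is the map
\[
E\to (S^kT^*\otimes E)/g_k,\qquad e\mapsto\zeta^k\otimes e .
\]
Its minors of size $\operatorname{rank}E$ define the {\em characteristic scheme}
$\Xi\subset\mathbb P(T^*_{\bbC})$. Equivalently, $\Xi$ is the Fitting scheme of
the sheaf associated to the graded $\bbC[\zeta]$-module $\bigoplus_l g_l^*$,
complexified if necessary. The equation is {\em elliptic} at the point if $\Xi$
has no real points. A nonsingular scheme is allowed to be empty or to have
components of different dimensions.

\subsection{Involutive symbols}\label{subsec:inv}
Let $N=(N_0,N_1,\dots)$ be a sequence of finite dimensional spaces such that
$N^*=\bigoplus N_j^*$ is a graded module over the polynomials in $\zeta$. We call
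$N$ {\em involutive} if the $\delta$-sequences
\begin{equation}\label{eq:delta}
0\to N_j\to T^*\otimes N_{j-1}\to\dots\to{\textstyle\bigwedge^j}T^*\otimes N_0
\end{equation}
are exact for all $j\geq1$. Let $C^j(N)$ be the cokernel of the last map, and let
$C^0(N)=N_0$. Exterior multiplication by $\zeta$ induces maps
$\sigma_q(\zeta):C^q(N)\to C^{q+1}(N)$.

\begin{lemma}\label{lemma:res}
If $N$ is involutive, the transposes of the $\sigma_q$ form a free resolution
of $N^*$.
\end{lemma}

\begin{proof}
Involutivity says that $\operatorname{Tor}_q$ of $N^*$ with the ground field is
concentrated in degree $q$. Hence $N^*$ is generated by $N_0^*$ with the linear
relations $C^1(N)^*$, that is, $N^*=\operatorname{coker}\sigma_0^t$.

The space $\bigoplus_{a+b+c=m}S^aT^*\otimes\bigwedge^bT^*\otimes N_c$ carries two
anticommuting differentials, $\delta$ and the de Rham differential. The
cohomology of the second lies in degree $b=0$. The cohomology of the first is
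$\bigoplus_b S^{m-b}T^*\otimes C^b(N)$, with induced differential
$\sigma(\partial)$. The latter complex is therefore exact for $b>0$. Now take
graded duals.
\end{proof}

Suppose that the $N_j$ are vector bundles and that $N$ is involutive at one
point. Then the sequences \eqref{eq:delta} with $j\leq n$ are exact nearby, so the
$C^q(N)$ are vector bundles near that point.

By the $\delta$-Poincar\'e lemma, the sequence $(N_0,g_{l+1},g_{l+2},\dots)$ is
involutive at a given point for all large $l$ and any space $N_0\supset g_l$. The
same holds for the graded dual of any finitely generated module in place of $g$.

\subsection{The Spencer sequence}
Let $R_k$ be linear and formally integrable, and let $\Theta$ be its sheaf of
smooth solutions. For large $l$ put $C^q=C^q(R_l,g_{l+1},g_{l+2},\dots)$. The
{\em Spencer sequence} is a complex of sheaves of smooth sections
\begin{equation}\label{eq:spencer}
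0\to\Theta\xrightarrow{j_l}C^0\xrightarrow{D_0}C^1\xrightarrow{D_1}\dots\to C^n\to0
\end{equation}
in which $D_q$ is a first order operator with symbol $\sigma_q$. It is exact at
$\Theta$ and $C^0$, and its cohomology does not depend on $l$. If $R_k$ is given by
$Pu=0$, exactness at $C^1$ means that $Pu=f$ is locally solvable whenever $f$
satisfies the formal compatibility conditions.

\begin{conj}[Spencer]\label{conj:sp}
If $R_k$ is elliptic, the sequence \eqref{eq:spencer} is exact.
\end{conj}

\section{Families of symbols}\label{section:symbols}
\subsection{Definitions}
A {\em family of symbols} consists of Hermitian spaces $E^0,\dots,E^n$ and maps
\[
\sigma_q(\lambda,\zeta)=\sum_{j=1}^nA^j_q(\lambda)\zeta_j:E^q\to E^{q+1},
\qquad \sigma_{q+1}\sigma_q=0,
\]
which depend smoothly on a real parameter $\lambda$ near $0\in\bbR^m$. We require
that, at $\lambda=0$, the transposed complex of free $\bbC[\zeta]$-modules be exact
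in positive degrees. By Lemma \ref{lemma:res}, the bundles $C^q(N)$ of
\ref{subsec:inv} give such a family once they are trivialized.

The family is {\em elliptic} if $\sigma_0(0,\xi)$ is injective for real
$\xi\neq0$. A free resolution splits off the support of the module it resolves.
Hence, for an elliptic family, the whole complex $\sigma(\lambda,\xi)$ is exact for
real $\xi\neq0$ and small $\lambda$.

Fix $\zeta_0\in\bbC^n\setminus0$. Let $\cO$ be the local ring of germs at
$(0,\zeta_0)$ of smooth functions of $(\lambda,\zeta)$ which are holomorphic in
$\zeta$, and let $\cM$ be the cokernel of $\sigma_0^t$ over $\cO$. A {\em coordinate
sequence} is a sequence $p=(p_1,\dots,p_c)$ in $\cO$, with $c\geq1$, such that at
$(0,\zeta_0)$ the $p_j$ vanish and the $d_\zeta p_j$ are linearly independent.

We call the family {\em semisimple} if, for every $\zeta_0\neq0$, the module $\cM$
is a finite (possibly empty) direct sum of modules $\cO/(p)$ with $p$ a coordinate
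sequence. We call it a {\em two-step family} if $E^q=E'^q\oplus E''^q$ and
\[
\sigma=\begin{pmatrix}\sigma'&\beta\\0&\sigma''\end{pmatrix},
\]
where $\sigma'$ and $\sigma''$ are elliptic semisimple families. The case $E''=0$
is included.

\subsection{The normal form}
\begin{lemma}\label{lemma:normal}
\begin{enumerate}
\item A semisimple family is isomorphic over $\cO$ to a direct sum of Koszul
complexes $(\bigwedge^\bullet\cO^c,\,p\wedge)$ of coordinate sequences and of trivial
complexes $\cO\xrightarrow{1}\cO$.
\item An elliptic family is semisimple if the Fitting scheme of
$\operatorname{coker}\sigma_0^t(0,\cdot)$ is nonsingular away from $\zeta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Gaussian elimination over $\cO$, the transposed complex is the sum of trivial
complexes and a free complex $F_\bullet$ whose differentials vanish at
$(0,\zeta_0)$. Its restriction to $\lambda=0$ is a minimal free resolution of
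$\cM|_{\lambda=0}$ over the ring of convergent power series.

(1) By the inverse function theorem with parameters, a coordinate sequence is
part of a system of holomorphic coordinates depending smoothly on $\lambda$. It is
therefore a regular sequence in $\cO$, and $\cM$ is resolved by a direct sum
$K_\bullet$ of Koszul complexes. Lift the identity of $\cM$ to a chain map
$F_\bullet\to K_\bullet$. At $\lambda=0$ this is a comparison map between two minimal
resolutions, hence an isomorphism. Its components are thus square matrices whose
determinants are units of $\cO$.

(2) Suppose $\cM\neq0$. The Fitting ideal of $\cM|_{\lambda=0}$ is generated by $c$
functions with independent differentials, and $c\geq1$ by ellipticity. It is not
contained in the square of the maximal ideal, so $F_0$ has rank one. Then
$\cM|_{\lambda=0}$ is the quotient by its Fitting ideal. Hence $F_1$ has rank $c$,
and the entries of $F_1\to F_0$ form a coordinate sequence.
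\end{proof}

\section{Poincar\'e type lemmas}\label{section:linear}
\subsection{The weighted estimate}
Let $B$ be the open unit ball in $\bbR^n$, let $\|\cdot\|$ be the $L^2$ norm, and put
\[
\varrho=1-|x|^2,\qquad\varphi=\varrho^{-2},\qquad\tau=\varrho^{-3}.
\]
Then $\nabla\varphi=4\tau x$, and the Hessian satisfies $\varphi''\geq4\tau$. We fix a
large integer $\kappa\geq2$ which depends only on $n$ (see \ref{subsec:calc}).

An {\em $\eps$-perturbation} of a family $\sigma$ is a sequence of operators
\[
D_q=\sum_jA_q^j(\lambda(x))\,\partial_j+a_q(x)
\]
with smooth coefficients on $B$ such that $\|\lambda\|_{C^\kappa(B)}\leq\eps$ and
$|a_q|\leq\eps$. We do not assume that $D_{q+1}D_q=0$. Put
$D_q^\varphi=e^{-\varphi}D_qe^{\varphi}$. An asterisk denotes the formal adjoint.

Our main technical result is the following.

\begin{thm}\label{thm:main}
Let $\sigma$ be an elliptic semisimple family. There are $\eps>0$ and $C$ such that
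\[
\|\tau^{1/2}u\|+\|\tau^{-1/2}\nabla u\|\leq
C\left(\|D_q^\varphi u\|+\|(D_{q-1}^\varphi)^*u\|\right)
\]
for every $\eps$-perturbation $D$, every $q\geq1$ and every $u\in C_c^\infty(B;E^q)$.
\end{thm}

The proof occupies Sections \ref{section:semi} and \ref{section:boundary}. We
first derive the consequences.

\subsection{A Hodge decomposition}\label{subsec:hodge}
Let $\sigma$ be a two-step family and $D$ an $\eps$-perturbation. For constants
$M\geq1$ and $\gamma>0$ put $\tau_M=\tau+M$ and
\[
\omega_q=\tau_M^{-q/2}e^{-\varphi}
\begin{pmatrix}1&0\\0&\gamma^{-1}\tau_M^{1/2}\end{pmatrix},
\qquad T_q=\omega_{q+1}D_q\,\omega_q^{-1}.
\]
The weights $\omega_q$ are bounded on $B$.

\begin{prop}\label{prop:hodge}
One can choose $M,\gamma,\eps$ and $C$, depending only on $\sigma$, so that the
following holds for $q\geq1$. For each smooth $f\in L^2(B;E^q)$ there is a smooth
$y$, depending linearly on $f$, such that $v=T_{q-1}^*y$ and $z=T_qy$ satisfy
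\[
f=T_{q-1}v+T_q^*z,\qquad \|y\|+\|v\|+\|z\|\leq C\|f\|.
\]
\end{prop}

\begin{proof}
The diagonal part $\bar D$ of $D$ is an $\eps$-perturbation of
$\sigma'\oplus\sigma''$, so Theorem \ref{thm:main} applies to it. The operators
$T_q\tau_M^{1/2}$ and $\tau_M^{1/2}T_q$ differ from $\bar D_q^\varphi$ by terms of three
kinds:
\begin{itemize}
\item diagonal terms of order zero, bounded by a multiple of
\[
|\nabla\log\tau_M|\leq6\tau^{4/3}/(\tau+M)\leq6M^{-1/6}\tau^{1/2};
\]
\item an upper right block
$\gamma\tau_M^{-1/2}(\beta(\lambda,\partial)+O(\tau))$;
\item a lower left block of order zero, bounded by $\eps\gamma^{-1}\tau_M^{1/2}$.
\end{itemize}
These terms and their adjoints, applied to $u$, are bounded pointwise by
\[
C\left(M^{-1/6}+\gamma+\eps\gamma^{-1}M^{1/2}\right)
\left(\tau^{1/2}|u|+\tau^{-1/2}|\nabla u|\right).
\]
Choose $M$ large, $\gamma$ small, and then $\eps$ small, so that they are absorbed by
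the left side of Theorem \ref{thm:main}. Applying the resulting estimate to
$\tau_M^{-1/2}u$ we get
\[
\|u\|^2\leq C\,Q(u,u),\qquad Q(u,u)=\|T_qu\|^2+\|T_{q-1}^*u\|^2,
\]
for compactly supported $u$.

By the Riesz theorem there is a unique $y$ in the $Q$-completion of $C_c^\infty$
such that $Q(y,u)=\langle f,u\rangle$ for all $u$. It obeys the stated bounds and
solves $(T_{q-1}T_{q-1}^*+T_q^*T_q)y=f$. This equation is elliptic in $B$, so $y$ is
smooth.
\end{proof}

We will use the cutoff functions $\chi_i=\chi(i\varrho)$, where $0\leq\chi\leq1$ is
smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. We have
$|\nabla\chi_i|\leq C/\varrho$, and the principal symbol of $T_q$ is $O(\varrho^{3/2})$.
Hence $[T_q,\chi_i]\to0$ uniformly. For the remainder $e=T_q^*z$, integration by parts
gives
\begin{equation}\label{eq:rem}
\|\chi_ie\|^2=\langle T_q(\chi_i^2e),z\rangle\leq
\left(\|\chi_iT_qe\|+o(1)\|\chi_ie\|\right)\|z\|.
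\end{equation}

\subsection{The Poincar\'e lemma for first order complexes}
\begin{cor}\label{cor:complex}
Let $D$ be a complex of first order operators with smooth coefficients near
$0\in\bbR^n$. Suppose that its symbols form a two-step family with parameter
$\lambda=x$. Then $D$ is exact in positive degrees on germs of smooth sections at
$0$, and every vector of $E^0$ is the value at $0$ of a solution of $D_0u=0$.
\end{cor}

\begin{proof}
Dilate the ball of radius $r$ to $B$ and multiply the operators by $r$. The result
is an $O(r)$-perturbation, which we again call $D$. Let $f$ be a germ of degree
$q\geq1$ with $D_qf=0$. Take $r$ so small that $f$ is smooth and closed on $\bar B$,
and apply Proposition \ref{prop:hodge} to $\omega_qf$. Since $T$ is a complex,
$T_qe=0$. By \eqref{eq:rem}, $e=0$. Thus $f=D_{q-1}(\omega_{q-1}^{-1}v)$.

For a constant section $\ell\in E^0$, the section $D_0\ell$ is $O(r|\ell|)$ with all
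its derivatives. We have just solved $D_0u_\ell=D_0\ell$ linearly in $\ell$, with
$\|\omega_0u_\ell\|\leq Cr|\ell|$. Interior elliptic estimates give
$|u_\ell(0)|\leq Cr|\ell|$. For small $r$ the map $\ell\mapsto\ell-u_\ell(0)$ is
therefore onto.
\end{proof}

\subsection{The Poincar\'e lemma for the Spencer sequence}
\begin{thm}\label{thm:spencer}
Let $R_k$ be a formally integrable linear equation with $C^\infty$ coefficients,
elliptic at $x\in X$. Suppose that one of the following holds.
\begin{enumerate}
\item The characteristic scheme at $x$ is nonsingular.
\item Near $x$ there are subbundles $g'_l\subset g_l$, $l\gg0$, with
$\delta g'_{l+1}\subset T^*\otimes g'_l$, such that the sheaves on
$\mathbb P(T^*_{x,\bbC})$ associated to $\bigoplus(g'_l)^*$ and to
$\bigoplus(g_l/g'_l)^*$ both have nonsingular Fitting schemes.
\end{enumerate}
Then the Spencer sequence is exact at $x$. Moreover, for every $l\geq k$, each
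element of $R_{l,x}$ is the jet of a smooth solution.
\end{thm}

The two schemes in (2) may coincide or may meet in any manner.

\begin{proof}
Case (1) is case (2) with $g'=g$. For large $l$ the sequences
\[
N'=(g'_l,g'_{l+1},\dots),\qquad N=(R_l,g_{l+1},\dots),\qquad N''=N/N'
\]
are involutive at $x$. The long exact sequence of $\delta$-cohomology shows that
\[
0\to C^q(N')\to C^q(N)\to C^q(N'')\to0
\]
is exact near $x$. Choose smooth splittings and trivializations. The modules dual
to $N'$ and $N''$ are a quotient and a submodule of $N^*$, so both families are
elliptic. They are semisimple by Lemma \ref{lemma:normal}(2). Hence Corollary
\ref{cor:complex} applies to \eqref{eq:spencer}. This proves the assertion on jets
for large $l$, and formal integrability gives it for all $l$.
\end{proof}

\begin{cor}
Suppose that $X$ is compact and that the hypotheses of Theorem \ref{thm:spencer}
hold at every point. Then $H^\bullet(X;\Theta)$ is finite dimensional, and its
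Euler characteristic is the topological index of the symbol complex $\sigma$.
\end{cor}

\begin{proof}
The sequence \eqref{eq:spencer} is a fine resolution of $\Theta$ by an elliptic
complex, to which the Atiyah--Singer theorem applies.
\end{proof}

\section{The Cartan--K\"ahler theorem in the smooth setting}\label{section:CK}
\subsection{The existence theorem}
\begin{thm}\label{thm:CK}
Let $R_k$ be a formally integrable, possibly nonlinear, $C^\infty$ equation. Suppose
that at a point of $R_k$ it is elliptic and has nonsingular characteristic scheme.
Then every point of a prolongation of $R_k$ lying over that point is the jet of a
smooth local solution.
\end{thm}

We begin by putting the equation in quasilinear form. Lift the given jet to
$R_{l+1}$, with $l$ large. By \cite{G2}, $R_{l+1}$ is a first order equation for
sections of $R_l\to X$. Its solutions are the $l$-jets of solutions of $R_k$, and its
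prolongation is $R_{l+2}$.

Choose fibered coordinates $(x,w)$ on $R_l$ in which the lifted jet is the $1$-jet
at $0$ of the section $w=0$. Apply \ref{subsec:inv} with $N_0$ the vertical tangent
bundle of $R_l$. This gives a real elliptic family $\sigma$ with parameter
$\lambda=(x,w)$. It is semisimple by Lemma \ref{lemma:normal}(2), and this is the only
way in which nonsingularity is used. The equation reads
\[
\Phi(w):=\sum_jA_0^j(x,w)\,\partial_jw-b(x,w)=0,\qquad b(0,0)=0 .
\]

Since $\sigma_1\sigma_0=0$, the expression $\sum A_1^j\partial_j(\Phi(w))$ depends only on
the $1$-jet of $w$. It vanishes where $\Phi$ does, because $R_{l+2}\to R_{l+1}$ is onto.
As $\Phi$ is a surjective affine function of $\partial w$, there is a smooth matrix $c$
such that
\begin{equation}\label{eq:bianchi}
\sum_jA_1^j(x,w)\,\partial_j(\Phi(w))=c(x,w,\partial w)\,\Phi(w)
\end{equation}
for all $w$.

\subsection{An approximate inverse}
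Let $|\cdot|_{m,\rho}$ be the norm of the H\"older space $C^{m,1/2}$ on the closed ball
of radius $\rho$, and put $|\cdot|_m=|\cdot|_{m,1}$. We write $C(t)$ for any quantity of
the form $C\exp(Ct^{-2})$.

Let $\cA$ be the space of real affine maps $\ell$ with $\sigma_0(0,\partial)\ell=0$. Choose a
projection $\pi$ of the space of real affine maps onto $\cA$ which respects the splitting
into constant and linear parts. For a function $V$, let $\pi V$ be the projection of
its $1$-jet at $0$.

\begin{lemma}\label{lemma:inverse}
Let $\sigma$ be a real elliptic semisimple family. Let $D_0,D_1$ be real operators as
in Section \ref{section:linear}, smooth on $\bar B$, with
$|\lambda|_{\kappa+1}+|a_0|_\kappa+|a_1|_\kappa\leq\eps$, where $\eps$ is small in terms of
$\sigma$. Suppose that
\[
D_1D_0=\sum_j b^j\partial_j+b^0,\qquad
\sum_j|b^j|_\kappa+|b^0|_{\kappa-1}\leq\eta\leq1 .
\]
Then for every real $f$, smooth on $\bar B$, with $D_1f=0$ there is a real smooth $V$ on
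$B$ such that $\pi V=0$ and, for $0<t\leq1/2$,
\[
|V|_{\kappa+1,1-t}\leq C(t)|f|_\kappa,\qquad
|f-D_0V|_{\kappa,1-t}\leq C(t)\,\eta^{1/2}|f|_\kappa .
\]
The constants depend only on $\sigma$.
\end{lemma}

\begin{proof}
First let $f$ be arbitrary, with $|f|_\kappa\leq m$ and $|D_1f|_{\kappa-1}\leq\eta m$. Apply
Proposition \ref{prop:hodge} to $\omega_1f$, with $E''=0$ and $q=1$. Put
$Sf=\omega_0^{-1}v$, so that $f-D_0Sf=\omega_1^{-1}e$. The operator $S$ is linear and real.
We have
\begin{equation}\label{eq:esys}
T_1e=\omega_2D_1f-T_1T_0v,\qquad T_0^*e=(T_1T_0)^*z,\qquad T_0v=\omega_1f-e .
\end{equation}
Since $T_1T_0=\tau_M^{-1}e^{-\varphi}D_1D_0e^\varphi$, we have
$|T_1T_0v|\leq C\eta(\tau^{-1}|\nabla v|+|v|)$.

By ellipticity, $\|\nabla u\|\leq C\|\sigma_0(\lambda,\partial)u\|$ for compactly supported $u$.
Taking $u=\chi_i\tau^{-1}v$ gives
\[
\|\chi_i\tau^{-1}\nabla v\|\leq C(\|\chi_iT_0v\|+\|v\|)\leq C(m+\|\chi_ie\|).
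\]
Inequality \eqref{eq:rem} now yields
$\|\chi_ie\|^2\leq Cm\left(\eta m+(\eta+o(1))\|\chi_ie\|\right)$. Hence
$\|e\|\leq C\eta^{1/2}m$.

Next we apply the interior Schauder estimates \cite{DN} three times, on decreasing
balls with radii between $1-t/4$ and $1-t$. After dilation of a ball of radius
$t^3/8$ to unit size, the operators $\tau_M^{1/2}T_q$, suitably normalized, have
uniformly bounded coefficients and are uniformly elliptic. The Schauder constants
are therefore bounded by powers of $1/t$. The weights and their inverses contribute
factors $C(t)$.
\begin{itemize}
\item The second order equation for $y$ bounds $y$ in $C^{\kappa+1,1/2}$, and hence $v$
and $z$ in $C^{\kappa,1/2}$, by $C(t)m$.
\item The first two equations of \eqref{eq:esys} form a system for $e$ with injective
symbol. Their right sides are at most $C(t)\eta m$ in $C^{\kappa-1,1/2}$. This bounds $e$
in $C^{\kappa,1/2}$ by $C(t)\eta^{1/2}m$.
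\item The last equation of \eqref{eq:esys} then bounds $v$ in $C^{\kappa+1,1/2}$ by
$C(t)m$.
\end{itemize}
Thus
\begin{equation}\label{eq:S}
|Sf|_{\kappa+1,1-t}\leq C(t)m,\qquad|f-D_0Sf|_{\kappa,1-t}\leq C(t)\eta^{1/2}m .
\end{equation}
Replacing $\eta$ by $1$ shows that the first inequality always holds with
$m=C|f|_\kappa$.

It remains to arrange that $\pi V=0$. For $\ell\in\cA$ we have
$|D_0\ell|_\kappa\leq C\eps|\ell|$ and $|D_1D_0\ell|_{\kappa-1}\leq C\eta|\ell|$. So
$\ell'=\ell-SD_0\ell$ satisfies
\begin{gather*}
|\pi\ell'-\ell|\leq C\eps|\ell|,\qquad|\ell'|_{\kappa+1,1-t}\leq C(t)|\ell|,\\
|D_0\ell'|_{\kappa,1-t}\leq C(t)\eta^{1/2}|\ell| .
\end{gather*}
For small $\eps$ there is an $\ell$ with $\pi\ell'=\pi Sf$ and $|\ell|\leq C|f|_\kappa$. Take
$V=Sf-\ell'$, and use \eqref{eq:S} with $m=|f|_\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:CK}}
For small $r>0$ we look for a solution of the form $w(rx)=rW(x)$. The equation
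becomes
\[
\Phi_r(W):=\sum_jA_0^j(rx,rW)\,\partial_jW-b(rx,rW)=0 .
\]
Let $W$ be smooth on a closed ball of radius $\rho\in[1/2,1]$, with
$|W|_{\kappa+1,\rho}\leq1$. Put $\eta=|\Phi_r(W)|_{\kappa,\rho}$ and suppose that $\eta\leq1$. Let
$D_0$ be the linearization of $\Phi_r$ at $W$, and let
\[
D_1=\sum_jA_1^j(rx,rW)\,\partial_j-r\,c(rx,rW,\partial W).
\]
Here $\lambda=(rx,rW)$, and the smallness hypothesis of Lemma \ref{lemma:inverse} holds
with $\eps=O(r)$.

By \eqref{eq:bianchi}, $D_1\Phi_r(W)=0$ for all $W$. Differentiating this identity in the
direction $V$ gives
\[
D_1D_0V=-r\sum_j(\partial_wA_1^j\cdot V)\,\partial_j\Phi_r
+r\left(r\,\partial_wc\cdot V+\partial_{\partial w}c\cdot\partial V\right)\Phi_r .
\]
The coefficients of this operator are $O(r\eta)$ in the norms of Lemma
\ref{lemma:inverse}. We apply the lemma, after dilation by $\rho$, to $f=\Phi_r(W)$.
As long as $|W-V|_{\kappa+1,(1-t)\rho}\leq1$, Taylor's formula gives
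\begin{equation}\label{eq:step}
|V|_{\kappa+1,(1-t)\rho}\leq C(t)\eta,\qquad
|\Phi_r(W-V)|_{\kappa,(1-t)\rho}\leq C(t)\eta^{3/2}.
\end{equation}

Start with $W_0=0$ and $\rho_0=1$, so that $\eta_0=O(r)$. Iterate with
\[
t_i=(i+2)^{-2},\qquad\rho_{i+1}=(1-t_i)\rho_i,\qquad W_{i+1}=W_i-V_i .
\]
The radii decrease to $1/2$. Since $\log C(t_i)=O((i+2)^4)$, the series
$\sum(2/3)^i\log C(t_i)$ converges. Hence \eqref{eq:step} gives
$\eta_i\leq(C'\eta_0)^{(3/2)^i}$, with $C'$ independent of $r$ and $i$. For small $r$ we get
$\sum C(t_i)\eta_i\leq1$, which justifies every step by induction.

The $W_i$ converge in $C^{\kappa+1,1/2}$ on the ball of radius $1/2$ to a solution $W$ with
$\pi W=0$. In particular $W(0)=0$. The equation at $x=0$ says that the $1$-jet of $W$ lies
in $\cA$, so this jet is zero. Finally, $W$ solves a first order linear system with
injective symbol whose coefficients and right side are as regular as $W$. By the
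Schauder theory it is smooth. \qed

\section{The estimate in the semiclassical setting}\label{section:semi}
\subsection{Review of the Weyl calculus}\label{subsec:calc}
For $0<h\leq1$ let $\Op(a)$ be the Weyl quantization of a matrix valued symbol
$a(x,\xi)$. Thus $\Op(i\xi)=h\partial$ and $\Op(a)^*=\Op(a^*)$. Let $S^m$ be the class of
symbols all of whose derivatives are $O((1+|\xi|)^m)$. We use the following facts
(\cite{Z}, Chapter 4, and \cite{H3}, Section 18.6). The errors are measured in the
operator norm on $L^2$.
\begin{enumerate}
\item $\Op(a)=O(1)$ for $a\in S^0$.
\item $\Op(a)\Op(b)=\Op(ab)+O(h)$ for $a\in S^m$, $b\in S^{-m}$ and $|m|\leq1$.
\item $[\Op(a),\Op(b)]=\frac hi\Op(\{a,b\})+O(h^2)$ for scalar $a,b\in S^0$, where
$\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$.
\item If $a\in S^0$ is Hermitian and $a\geq0$, then $\Op(a)\geq-Ch$.
\end{enumerate}
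The constants involve only a number of derivatives of the symbols which depends on
$n$. We take $\kappa$ to exceed that number by at least two.

\subsection{The local estimate}
\begin{thm}\label{thm:semi}
Let $\sigma$ be an elliptic semisimple family and let $A\geq1$. There are $\eps>0$ and $C$
with the following property. Let $0<\mu\leq1$ and $0<h\leq\eps\mu$. Let $\Psi$ and $\lambda$ be
real and smooth on $\{|x|\leq2\}$, with
\begin{gather*}
|\nabla\Psi|\geq A^{-1},\qquad\|\nabla\Psi\|_{C^\kappa}\leq A,\qquad\Psi''\geq\mu,\\
|\lambda|\leq\eps,\qquad\|\nabla\lambda\|_{C^{\kappa-1}}\leq\eps\mu .
\end{gather*}
Put $L_q=\sigma_q(\lambda(x),h\partial+\nabla\Psi)$. Then
\[
(h\mu)^{1/2}\|u\|\leq C\left(\|L_qu\|+\|L_{q-1}^*u\|\right)
\]
for all $q\geq1$ and $u\in C_c^\infty(B;E^q)$.
\end{thm}

The rest of this section contains the proof. All constants are independent of $h$,
$\mu$, $\Psi$, $\lambda$ and of the small number $\eps$. We omit the index $q$ where it is
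clear, assume $\|u\|=1$, and put
\[
s=(h\mu)^{1/2},\qquad\text{so that}\quad h/s\leq\eps^{1/2}.
\]
Functions of $(\lambda,\zeta)$ are regarded as symbols through the substitution
$\lambda=\lambda(x)$, $\zeta=\nabla\Psi(x)+i\xi$.

Choose $\theta(x)$ supported in $|x|<2$ and equal to $1$ for $|x|\leq3/2$. We may replace
$L$ by $\Op(\theta\sigma)$, since this changes $Lu$ and $L^*u$ by $O(h)$. Put
\[
t=(\|Lu\|+\|L^*u\|)/s .
\]
We have to bound $t$ from below.

\subsection{Microlocalization}
By ellipticity there is an $R$ such that $\sigma^*\sigma+\sigma\sigma^*\geq C^{-1}|\xi|^2$ for
$|\xi|\geq R/2$. The values of $\zeta$ with $|\xi|\leq R$ lie in a fixed compact subset of
$\bbC^n\setminus0$. Cover it by finitely many small open sets on which Lemma
\ref{lemma:normal}(1) gives, for small $\lambda$, invertible matrices $G_q(\lambda,\zeta)$ such
that
\[
k_q=G_{q+1}\sigma_qG_q^{-1}
\]
is a direct sum of Koszul complexes and trivial complexes. We may assume that $G_q$,
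$G_q^{-1}$ and the coordinate sequences $p$ have bounded derivatives, and that the
$d_\zeta p_j$ are uniformly independent.

Take a partition of unity in $\zeta$ on the compact set, subordinate to this cover.
Take also a function $\theta_0(x)$ supported in $|x|<5/4$ and equal to $1$ on $B$. We get a
finite decomposition
\[
\theta_0=\psi_\infty+\sum\psi_0 ,
\]
where $\psi_\infty$ is supported in $|\xi|\geq R$, and each $\psi_0$ has compact support over
one set of the cover. We can write $\psi_\infty=b\sigma+b'\sigma^*$ with $b,b'\in S^{-1}$.
Therefore
\begin{equation}\label{eq:infty}
\|\Op(\psi_\infty)u\|\leq C(st+h).
\end{equation}

Fix one $\psi_0$. Choose real cutoffs $\psi_1,\psi_2$, each the product of a fixed function of
$x$ and a fixed function of $\zeta$. We take them supported in $|x|<3/2$ and over the same
set of the cover, with $\psi_{j+1}=1$ near the support of $\psi_j$. Consider the bounded
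operators
\[
K_q=\Op(\psi_2k_q),\qquad Y=\Op(\psi_1),\qquad H_q=\Op(\psi_1G_q^{-1}).
\]
The spaces of the complex $k$ carry their standard Hermitian metrics. The operator
$Y$ is self-adjoint, and $[K,Y]=O(h)$.

\begin{lemma}\label{lemma:K}
For $\eps$ small and $q\geq1$ we have $\|K_qK_{q-1}Y\|\leq C\eps s^2$, and every $y\in L^2$ of
degree $q$ satisfies
\[
s\|Yy\|\leq C\left(\|Ky\|+\|K^*y\|+h\|y\|\right).
\]
\end{lemma}

\begin{proof}
Both statements are clear on a trivial summand. On a Koszul summand
$K=\sum\mathsf e_jP_j$, where $P_j=\Op(\psi_2p_j)$ and $\mathsf e_j$ is exterior
multiplication by the $j$-th basis vector. Since $p_j$ is holomorphic in $\zeta$,
\[
\partial_\xi p_j=i\,\partial_\zeta p_j,\qquad
\partial_xp_j=\Psi''\partial_\zeta p_j+O(\eps\mu).
\]
The Hessian is real and symmetric, so
\[
\{p_j,p_l\}=O(\eps\mu),\qquad
\tfrac1i\{p_j,\bar p_l\}=2\Psi''(\partial_\zeta p_j,\overline{\partial_\zeta p_l})+O(\eps\mu).
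\]
The same bounds hold for the derivatives of the error terms, each of which contains
a derivative of $\lambda$ as a factor.

We have $K^2=\sum_{j<l}\mathsf e_j\mathsf e_l[P_j,P_l]$. Hence
$K^2Y=O(\eps h\mu+h^2)=O(\eps s^2)$.

For the second statement we use the identity
\[
K^*K+KK^*=\sum_jP_j^*P_j+\sum_{j,l}\mathsf e_j\mathsf e_l^*\,[P_j,P_l^*].
\]
On the support of $\psi_1$ the Hermitian matrix $(\frac1i\{p_j,\bar p_l\})$ is at least
$c_1\mu$, with $c_1>0$ fixed. The same is then true of
$\Lambda=\sum\frac1i\{p_j,\bar p_l\}\mathsf e_j\mathsf e_l^*$ in every degree $q\geq1$. Applying
(4) to $\psi_1^2(\Lambda-c_1\mu)$ we get
\begin{align*}
\|KYy\|^2+\|K^*Yy\|^2&\geq h\langle\Op(\psi_1^2\Lambda)y,y\rangle-Ch^2\|y\|^2\\
&\geq c_1s^2\|Yy\|^2-Ch^2\|y\|^2 .
\end{align*}
It remains to commute $Y$ with $K$ and $K^*$.
\end{proof}

\subsection{Change of frame}
The matrices $G_q$ need not be unitary, so they do not intertwine $L^*$ and $K^*$. We
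therefore use Lemma \ref{lemma:K} to construct an approximate primitive, which can be
carried from one frame to the other.

Put $f=\Op(\psi_0G_q)u$. By (2),
\begin{gather*}
Yf=f+O(h),\qquad\|Kf\|\leq C(st+h),\\
Hf=\Op(\psi_0)u+O(h),\qquad HK=LH+O(h).
\end{gather*}
Let $y=(K^*K+KK^*+h^2)^{-1}f$, and define $I\geq0$ by
\[
I^2=\|Ky\|^2+\|K^*y\|^2+h^2\|y\|^2=\langle f,y\rangle .
\]
By Lemma \ref{lemma:K}, $I^2\leq C\|Yy\|+Ch\|y\|\leq CI/s$. Thus $I\leq C/s$.

The sections $v=YK^*y$ and $z=YKy$ therefore have norm at most $C/s$. Applying $Y$ to
the equation for $y$ gives
\begin{equation}\label{eq:dec}
f=Kv+K^*z+O(h/s).
\end{equation}
Pair \eqref{eq:dec} with $K^*z$. By Lemma \ref{lemma:K}, $\|K^2v\|\leq C\eps s$. Hence
\[
\|K^*z\|^2\leq\left(\|Kf\|+\|K^2v\|\right)\|z\|+C(h/s)\|K^*z\| ,
\]
which gives $\|K^*z\|^2\leq C(t+\eps^{1/2})$.

Now apply $H$ to \eqref{eq:dec}. We obtain
\[
\Op(\psi_0)u=LHv+HK^*z+O(h/s).
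\]
Pairing with $u$ gives
\[
|\langle\Op(\psi_0)u,u\rangle|\leq\|Hv\|\,\|L^*u\|+C\|K^*z\|+Ch/s
\leq C(t+t^{1/2}+\eps^{1/4}).
\]
Sum over the finitely many $\psi_0$ and add \eqref{eq:infty}. Since $\theta_0u=u$, we find
\[
1\leq C(t+t^{1/2}+\eps^{1/4}).
\]
For small $\eps$ this bounds $t$ from below, and Theorem \ref{thm:semi} is proved. \qed

\section{Rescaling at the boundary}\label{section:boundary}
We return to the notation of Theorem \ref{thm:main}. For $u\in C_c^\infty(B;E^q)$, $q\geq1$,
we write
\[
\mathcal E(u)=\|D^\varphi_qu\|+\|(D^\varphi_{q-1})^*u\| .
\]

\subsection{The estimate modulo a compact term}
\begin{lemma}\label{lemma:compact}
There are $\eps>0$, a constant $C$ and a compact set $B_0\subset B$ such that, for every
$\eps$-perturbation,
\[
\|\tau^{1/2}u\|+\|\tau^{-1/2}\nabla u\|\leq C\left(\mathcal E(u)+\|u\|_{L^2(B_0)}\right).
\]
\end{lemma}

\begin{proof}
Let $x_0\in B$ be a point at which $\varrho_0=\varrho(x_0)$ is small. Put
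\[
\mu=\varrho_0/8,\qquad h=8\varrho_0^2,\qquad x=x_0+\mu x',\qquad\Psi(x')=h\varphi(x).
\]
For $|x'|\leq2$ we have $\varrho_0/2\leq\varrho\leq3\varrho_0/2$. Thus
$\nabla\Psi=4(\varrho_0/\varrho)^3x$ is bounded with all its derivatives in $x'$, and is bounded
away from zero. Moreover $\Psi''\geq4(2/3)^3\mu\geq\mu$. The derivatives of $\lambda$ in $x'$ of
orders $1$ to $\kappa$ are $O(\eps\mu)$. Finally,
\[
h/\mu=64\varrho_0,\qquad h\mu=\varrho_0^3,\qquad\varrho_0^3D_q^\varphi=L_q+\varrho_0^3a_q .
\]
So Theorem \ref{thm:semi} applies when $\eps$ and $\varrho_0$ are small. It gives
$\|\tau^{1/2}u\|\leq C\mathcal E(u)$ for $u$ supported in the ball of radius $\varrho_0/8$ about
$x_0$.

A Whitney covering provides smooth functions $\theta_i$, $i\geq0$, with $\sum\theta_i^2=1$ on $B$
and $\sum|\nabla\theta_i|^2\leq C\varrho^{-2}$. Here $\theta_0$ has compact support in $B$, and each
of the other $\theta_i$ is supported in a ball of the kind just considered. Summing the
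squares of the estimates for $\theta_iu$ gives
\[
\|\tau^{1/2}u\|^2\leq C\mathcal E(u)^2+C\|\varrho^{-1}u\|^2+\|\tau^{1/2}\theta_0u\|^2 .
\]
Since $\varrho^{-2}=\varrho\tau$, the middle term is absorbed outside a compact set. This bounds
$\|\tau^{1/2}u\|$.

By ellipticity and Plancherel's theorem, every compactly supported $f$ satisfies
\[
\|\nabla f\|\leq C\Bigl\|\sum_jA^j_q(\lambda)\partial_jf\Bigr\|
+C\Bigl\|\sum_jA^j_{q-1}(\lambda)^*\partial_jf\Bigr\|
\]
for $\lambda=0$, and hence also when $\sup|\lambda|$ is small. Take $f=\tau^{-1/2}u$ and use
$|\nabla\varphi|\leq4\tau$. This gives
$\|\tau^{-1/2}\nabla u\|\leq C(\mathcal E(u)+\|\tau^{1/2}u\|)$.
\end{proof}

\subsection{Constant coefficients}
We need the theorem of Ehrenpreis and Malgrange (\cite{H2}, Section 7.6). It says that
a complex of constant coefficient operators is exact on the smooth functions on a convex
open set, in every degree in which the transposed complex of free
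$\bbC[\zeta]$-modules is exact.

\begin{lemma}\label{lemma:const}
Let $D=\sigma(0,\partial)$ and $q\geq1$. If $u\in L^2(B;E^q)$ satisfies $D_q^\varphi u=0$ and
$(D_{q-1}^\varphi)^*u=0$ in $B$, then $u=0$.
\end{lemma}

\begin{proof}
By ellipticity $u$ is smooth. The section $f=e^\varphi u$ is $D$-closed. So is
$f_r(x)=f(rx)$, which for $r<1$ is defined on the larger ball $r^{-1}B$. Hence
$f_r=D_{q-1}v_r$ with $v_r$ smooth on that ball.

The section $e^{-\varphi}v_r$ vanishes to infinite order at $\partial B$. We may therefore
integrate by parts:
\[
\langle e^{-\varphi}f_r,u\rangle=\langle D^\varphi_{q-1}(e^{-\varphi}v_r),u\rangle=0 .
\]
Since $\varphi$ increases along rays, $\|e^{-\varphi}f_r\|\leq r^{-n/2}\|u\|$. As $r\to1$, the
sections $e^{-\varphi}f_r$ tend to $u$ locally uniformly, and hence weakly in $L^2$. Thus
$\|u\|^2=0$.
\end{proof}

\begin{cor}
Theorem \ref{thm:semi} implies Theorem \ref{thm:main}.
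\end{cor}

\begin{proof}
Suppose that Theorem \ref{thm:main} fails. Then there are a degree $q\geq1$,
$\eps_i$-perturbations with $\eps_i\to0$, and compactly supported sections $u_i$ of degree
$q$ such that
\[
\|\tau^{1/2}u_i\|+\|\tau^{-1/2}\nabla u_i\|=1,\qquad\mathcal E(u_i)\to0 .
\]
By Rellich's theorem a subsequence converges in $L^2_{loc}(B)$ to some $u\in L^2(B)$. By
Lemma \ref{lemma:compact}, $u\neq0$. But $u$ satisfies the two equations of Lemma
\ref{lemma:const}, which is a contradiction.
\end{proof}

\end{document}
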